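\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PY}{\mathbb PY}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Ht}{Ht}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Avg}{Avg}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Lie}{Lie}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
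\newtheorem{example}[theorem]{Example}
\renewcommand{\theenumi}{\roman{enumi}}

\begin{document}
\title[Selmer groups of hyperelliptic Jacobians]{The average size of the 2-Selmer group of a hyperelliptic Jacobian, in every genus and over every number field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We order the curves $y^2=f(x)$, with $f$ of degree $2g+2$ over a number field, by the size of their coefficients. We prove that the $2$-Selmer groups of their Jacobians have average size $3+3\rho$, where $\rho$ is the proportion of curves whose $\Pic^1$ is everywhere locally soluble. For even $g$ this is the value $6$ conjectured by Poonen and Rains. For odd $g$ it lies strictly between $3$ and $6$. In all cases the average Mordell--Weil rank is at most $5/2$. The proof represents Selmer elements by minimised points on forms of the Lagrangian Grassmannian.
\end{abstract}

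\maketitle

\section{Introduction}

\subsection{Families of hyperelliptic curves}

Let $k$ be a number field of degree $d$, with adele ring $\A$. For a finite place $v$, let $\cO_v$ be the valuation ring and $q_v$ the order of the residue field. Absolute values are normalised so that the product formula holds. Adelic measures are Tamagawa measures, with $\vol(\cO_v)=1$.

Fix $g\geqslant1$, and put $m=g+1$ and $n=2m$. Let $\cB$ be the affine space of polynomials $f=f_nx^n+\dots+f_0$, and let $\Delta(f)$ be the discriminant of $f$ as a binary form of degree $n$. Let $\cB^0\subset\cB$ be given by $f_n\Delta\ne0$. For $f\in\cB^0$, let $C_f$ be the smooth projective curve $y^2=f(x)$ and $J_f$ its Jacobian. If $f\in\cB^0(k)$ then $\Sel(f)$ denotes the $2$-Selmer group of $J_f$ over $k$.

\begin{definition}
A {\em family} $\Sigma$ is a collection of bounded sets $\Sigma_v\subset\cB(k_v)$, each of positive measure and with boundary of measure zero. For finite $v$ we require $\Sigma_v\subset\cB(\cO_v)$, with equality for almost all $v$. For $X>0$ we put
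\[ \cF(X)=\{f\in\cB^0(k): f\in\Sigma_v\text{ for }v\nmid\infty,\ \ f/X\in\Sigma_v\text{ for }v\mid\infty\}, \]
and write $\Avg_X$ for the average over $\cF(X)$.
\end{definition}

Note that $\#\cF(X)\sim X^{d(n+1)}\prod_v\vol(\Sigma_v)$.

\begin{definition}
Let $\rho_v$ be the proportion of $f\in\Sigma_v$ for which the torsor $\Pic^1_{C_f}$ has a $k_v$-point. We put $\rho(\Sigma)=\prod_v\rho_v$.
\end{definition}

\begin{example}
Take all $f$ with integral coefficients whose conjugates have modulus at most $X$. If $g$ is even then $\Pic^1\cong\Pic^{g-1}$ has a point over every local field \cite{Li,PSt}, so $\rho=1$. If $g$ is odd then $\Pic^1$ has a $k_v$-point exactly when $C_f$ has a point of odd degree over $k_v$. This fails when $f$ is a uniformiser times a polynomial with irreducible reduction of degree $n$. On the other hand $\rho_v>0$, and $\rho_v=1-O(q_v^{-2})$ by the proof of Theorem~\ref{thm:min}. So $0<\rho<1$. For odd $g$, the subfamily of negative definite polynomials over $\Q$ has $\rho=0$.
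\end{example}

\subsection{Relation to earlier work}

Bhargava and Shankar \cite{BS} showed that the $2$-Selmer groups of elliptic curves over $\Q$ have average size $3$. Hyperelliptic curves with a marked rational point were treated by Bhargava and Gross \cite{BG} and by Shankar and Wang \cite{SW}. Bhargava, Shankar and Wang \cite{BSW} extended the resulting upper bounds, $3$ for a Weierstrass point and $6$ otherwise, to global fields.

For curves with no marked point, Poonen and Rains \cite[Conjecture~1.8(b)]{PR} predicted the average $6$ when $g$ is even, and explicitly made no prediction when $g$ is odd. (They bound the height of each coefficient, whereas we use integral coefficients in a box.) Bhargava, Shankar and Swaminathan \cite{BSS} constructed integral orbits for the Selmer elements over $\Q$, assuming for odd $g$ that $C_f$ is locally soluble. They proved the upper bound $6$ for locally soluble curves of genus $1$, ordered by the height of the Jacobian, and announced it for locally soluble curves of any genus.

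Here we determine the average for every $g$ and $k$, with no solubility hypothesis. To our knowledge even the boundedness of the average rank is new for odd $g\geqslant3$. The difficulty in odd genus is that a rational divisor class need not contain a rational divisor. The Selmer elements are then spread over infinitely many quaternionic forms of an orthogonal group.

Our description of orbits by self-adjoint operators follows \cite{BG,SW,BSS}, and the adelic arrangement of the count follows Poonen \cite{Po}. Rational points on flag varieties were counted in \cite{FMT,Pe,MS}; we use the mixing method of Margulis and of Eskin and McMullen \cite{EM}. For the lower bound we follow Bhargava's strategy \cite{Bh} of reducing to Ekedahl's sieve \cite{Ek}. The reduction uses the quadratic forms of \cite{Za,PR}, and a comparison of Selmer groups differing at one place, as in \cite{KMR}. For $n=6$, the change of lattice in Lemma~\ref{lem:lattice}(ii) is Operation~1 or~3 in the minimisation algorithm of Fisher and Liu \cite{FL}.

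\section{Statement of the theorem}

\begin{theorem}\label{thm:main}
For every family $\Sigma$,
\[ \lim_{X\to\infty}\Avg_X\#\Sel(f)=3+3\rho(\Sigma). \]
\end{theorem}

Let $S\subset T$ be finite sets of places. We write $\Sigma^S$ for the part of $\Sigma$ where, for $v\in T$, the torsor $\Pic^1$ has no $k_v$-point exactly when $v\in S$. These conditions are open and closed in $\cB^0(k_v)$. So each $\Sigma^S$ is a family, unless it has measure zero.

\begin{corollary}
We have $\limsup_{X\to\infty}\Avg_X\operatorname{rank}J_f(k)\leqslant\frac32+\rho(\Sigma)$.
\end{corollary}

\begin{proof}
For integers $j\geqslant0$ we have $j\leqslant2^j/2$ and $j\leqslant1+2^j/4$. Apply the theorem and the first inequality to $\Sigma^S$ for $S\ne\emptyset$, and the second inequality to $\Sigma^\emptyset$. Then let $T$ increase.
\end{proof}

In Section~\ref{sec:models} we represent Selmer elements by points on cones over flag varieties, and in Section~\ref{sec:min} we minimise them. Sections~\ref{sec:weights} and~\ref{sec:sieve} count and sieve these points, and Section~\ref{sec:proof} combines the results. We refer to \cite{PlR} for reduction theory, strong approximation and the Galois cohomology of semisimple groups.

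\section{Models}\label{sec:models}

Let $V=k^n$, with the symmetric bilinear form whose matrix has ones on the antidiagonal and zeros elsewhere. Give $V\oplus V$ the symplectic form $\langle u,v'\rangle-\langle v,u'\rangle$, and put
\[ G=\SO(V)/\mu_2,\qquad H=\operatorname{Sp}(V\oplus V),\qquad E=\wedge^n(V\oplus V). \]
Since $n$ is even, $G\subset H/\mu_2$ acts on $E$. It commutes with the natural subgroup $\SL_2\subset H$. Let $Y\subset E\setminus\{0\}$ be the cone over the Lagrangian Grassmannian $\PY$, and let $\cL_y$ be the Lagrangian attached to $y\in Y$. The $n$th exterior power of $(u,v)\mapsto xu-v$ is a $G$-invariant linear map $E\to\cB$, written $y\mapsto f_y$.

\begin{definition}
A {\em model} for $f\in\cB^0$ is a point $y\in Y$ with $f_y=f$.
\end{definition}

The models for $f$ are the points $f_n\bigwedge_i(e_i,\theta e_i)$, where $\theta$ is a self-adjoint operator on $V$ with characteristic polynomial $h=f/f_n$.

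Let $p$ be a monic polynomial over a field $K$, and let $a$ be prime to $p$. We write $R(p,a)$ for the $K[x]$-module $K[x]/(p)$, with the form sending $(u,v)$ to the coefficient of $x^{\deg p-1}$ in $auv$ mod $p$. For separable $p$ this is $\operatorname{Tr}(auv/p')$. If $p_1$ and $p_2$ are coprime then
\begin{equation}\label{eq:crt}
R(p_1p_2,a)\cong R(p_1,ap_2)\perp R(p_2,ap_1).
\end{equation}
If $a$ is constant and $\deg p$ is even then the form is split, as the polynomials of degree less than $\frac12\deg p$ are isotropic. In particular a unipotent change of basis, polynomial in $h$, identifies $R(h,1)$ with $V$. Multiplication by $x$ then gives a model $y_f$ that depends algebraically on $f$.

Now let $K\supset k$, $f\in\cB^0(K)$ and $L=K[x]/(f)$. The stabiliser of the operator $x$ in $\mathrm O(V)/\mu_2$ is $\cM=(\operatorname{Res}_{L/K}\mu_2)/\mu_2$. So $G(\overline K)$ is transitive on the models for $f$, and the stabiliser of $y_f$ is
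\[ J_f[2]=\ker(\operatorname{Norm}:\cM\to\mu_2). \]
Let $c\in H^1(K,J_f[2])$ be the image of $-1$ under the connecting map. We call the classes $0$ and $c$ {\em distinguished}. We call $\alpha\in H^1(K,J_f[2])$ {\em split} if its image in $H^1(K,G)$ is trivial.

Let $\Xi$ be the character group of the centre of $\operatorname{Spin}(V)$. It has order $4$. Each $\chi\in\Xi$ gives a map $H^1(K,G)\to\Br K$, and so a class $\chi(\alpha)\in\Br K$. Let $b\in\Xi$ be the central character of $V$, and $Q\in\Xi$ that of a half-spin representation. We use three known facts.
\begin{itemize}
\item[(F1)] The class $c$ maps to $[\Pic^1]\in H^1(K,J_f)$, and $b(\alpha)=\alpha\cup c$. The image of $\alpha$ in $H^1(K,\cM)$ lies in $L^\times/K^\times L^{\times2}$ if and only if $b(\alpha)=0$. For the Kummer class of a point of $J_f(K)$, this happens exactly when the point is represented by a $K$-rational divisor. The image is then given by the $x-T$ map. See \cite[Sections~6--10]{PSc}.
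\item[(F2)] We have $Q(\alpha+\alpha')-Q(\alpha)-Q(\alpha')=\alpha\cup\alpha'$. This is Zarhin's formula for a central extension \cite{Za}. It applies because two even sign changes, with supports $I$ and $I'$, lift to elements of $\operatorname{Spin}(V)$ with commutator $(-1)^{\#(I\cap I')}$, which is their Weil pairing.
\item[(F3)] For $K=k_v$, the image $W_v=W_v(f)$ of $J_f(k_v)$ in $H^1(k_v,J_f[2])$ is its own annihilator, and has order $|2|_v^{-g}\#J_f[2](k_v)$.
\end{itemize}
We put $W_v^0=W_v\cap\ker b$. Its annihilator is $W_v^+=W_v+\langle c\rangle$. The index $[W_v:W^0_v]$ is $1$ if $\Pic^1$ has a $k_v$-point, and $2$ otherwise. These groups are locally constant in $f$, because in a smooth proper family (here, of $2$-coverings) having a $k_v$-point is an open and closed condition.

Suppose $\alpha$ maps to the class of $a\in L^\times$. Then $\alpha$ is split if and only if $R(h,a)$ is a split quadratic space. Indeed $H^1(K,G)\to H^1(K,\mathrm O(V)/\mu_2)$ has trivial kernel, since $\mathrm O(V)$ contains a rational reflection.

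Twisting by a cocycle $\beta$ with values in $G$ gives forms $G_\beta,H_\beta,E_\beta,Y_\beta$ and a map $Y_\beta\to\cB$. A model $y=\gamma y_f\in Y_\beta(K)$, with $\gamma\in G(\overline K)$, has a {\em class} $\alpha$ given by $\alpha_\sigma=\gamma^{-1}\beta_\sigma\sigma(\gamma)$. This identifies the $G_\beta(K)$-orbits of models for $f$ with the classes in $H^1(K,J_f[2])$ that map to $\beta$. Every stabiliser is $J_f[2](K)$. If $\beta=1$ then $(V,\theta)$ is isomorphic to $R(h,a)$ after scaling the form. We call $y\in Y_\beta(k)$ {\em admissible} if it is a model whose class is not distinguished.

\begin{lemma}\label{lem:adm}
Let $y\in Y_\beta(k)$ be admissible. Let $F\subset V\otimes\overline k$ be an isotropic subspace of dimension $j\geqslant1$ with $\beta_\sigma\sigma(F)=F$ for all $\sigma$. Then $l=\dim\cL_y\cap(F\oplus F)$ satisfies $l\leqslant j-1$. If $j=m$ then $l\leqslant m-2$.
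\end{lemma}

\begin{proof}
We have $l=\dim F\cap\theta^{-1}F$. As $\theta$ has distinct eigenvalues, none of its eigenvectors is isotropic. So $F$ has no non-zero $\theta$-stable subspace, and $l<j$.

Suppose $j=m$ and $l=m-1$. We may assume $y=y_f$ and $\beta=\alpha$. The subspace $F\cap\dots\cap\theta^{-i}F$ has codimension at most $i$ in $F$. So $F$ contains $u,xu,\dots,x^{m-1}u$ for some $u\ne0$, and these form a basis by the first paragraph. Then $u^2$ is orthogonal to $1,\dots,x^{n-2}$, and so is a non-zero constant. After scaling, $u$ defines a point of $\cM$, which is determined by $F$. Hence $\alpha_\sigma=u/\sigma(u)$, and $\alpha$ is distinguished.
\end{proof}

\begin{lemma}\label{lem:div}
Let $\alpha$ be the Kummer class of a point of $J_f(K)$, with $b(\alpha)=0$. Then $\alpha$ is split. Its image in $H^1(K,\cM)$ is represented by a monic separable polynomial $a$ of degree $n$, prime to $f$, such that $f$ is a square mod $a$.
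\end{lemma}

\begin{proof}
Represent the point by a rational divisor, and add $m$ fibres of $x$. The result has degree $2g+2$ and is very ample. A general member of its linear system has $n$ distinct $x$-coordinates, none of which is infinite or a root of $f$. By (F1) we may take $a$ to have these roots. By~\eqref{eq:crt}, for $t\in K^\times$ we have
\begin{equation}\label{eq:glue}
R(ah,t)\cong R(h,ta)\perp R(a,tf_n).
\end{equation}
So $R(h,a)$ is split by Witt cancellation.
\end{proof}

\begin{lemma}\label{lem:Q}
If $g$ is odd then $\Xi=\{0,b,Q,Q+b\}$, and we may choose $Q$ so that it vanishes on $W_v(f)$ for all $v$ and $f$.
\end{lemma}

\begin{proof}
The first claim holds as $4\mid n$. Multiplication by $2$ on the relative Jacobian $\mathcal J\to\cB^0$ gives classes $b,Q\in\Br\mathcal J$. By Lemma~\ref{lem:div}, the class $Q$ dies in the function field of the Severi--Brauer variety of $b$ over $k(\mathcal J)$. By Amitsur's theorem \cite{Am} it is therefore $0$ or $b$ in $\Br k(\mathcal J)$. The same holds in $\Br\mathcal J$, as $\mathcal J$ is smooth. In the second case replace $Q$ by $Q+b$.
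\end{proof}

The form $dy=f_n^n\,df_n\wedge d\theta$ extends to an $H$-invariant gauge form on $Y$, homogeneous of degree $n+1$. Let $d\gamma$ be an invariant gauge form on $G$. The map $(\gamma,f)\mapsto\gamma y_f$ is \'etale, and the ratio $dy/(d\gamma\wedge df)$ is a unit on $\cB^0$. This unit is $\SL_2$-invariant and homogeneous of degree $0$, so it is constant. We scale $d\gamma$ to make it $1$. Both forms descend to every twist, and for $\phi\geqslant0$ on $Y_\beta(k_v)$ we obtain
\begin{equation}\label{eq:jac}
\int\phi\,dy=\int_{\cB^0(k_v)}\frac1{\#J_f[2](k_v)}\sum_y\int_{G_\beta(k_v)}\phi(\gamma y)\,d\gamma\,df,
\end{equation}
where $y$ runs over the orbits of models for $f$.

Finally, let $Z\subset Y\cup\{0\}$ be the closed $G$-stable cone where at least one of the following holds:
\begin{itemize}
\item the binary form $f_y$ is zero or has at most $n-2$ distinct roots;
\item some map $(u,v)\mapsto x_1u-x_2v$, with $(x_1,x_2)\neq0$, has kernel of dimension at least $2$ on $\cL_y$.
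\end{itemize}
This cone has codimension at least $2$. Indeed the locus $f_y=0$ lies in two distinct irreducible Schubert divisors. Elsewhere we may use $\SL_2$ to assume $f_n\ne0$. There the characteristic polynomial map on self-adjoint operators is flat \cite{KR}, and symmetric matrices of corank at least $2$ have codimension $3$.

\section{Minimisation}\label{sec:min}

In this section $K=k_v$, and $\|\cdot\|$ is the maximum norm in a fixed basis. If $f(r)\ne0$ and $\tilde\theta=(\theta-r)^{-1}$ then
\begin{equation}\label{eq:move}
y=f(r)\textstyle\bigwedge_i\bigl(\tilde\theta e_i,(1+r\tilde\theta)e_i\bigr).
\end{equation}
At finitely many places a crude bound is enough.

\begin{lemma}\label{lem:crude}
Fix $v$ and $\beta$. Every $G_\beta(K)$-orbit of models for $f$ contains a point with $\|y\|\ll\|f\|$.
\end{lemma}

\begin{proof}
Choose $r\in\{0,\dots,n\}$ with $|f(r)|\gg\|f\|$. Then $\tilde\theta$ has bounded eigenvalues. The span of its powers is a $K$-point of a fixed homogeneous space for $G_\beta$, namely the variety of conjugates of the operators that are diagonal in an orthogonal basis. By the finiteness theorem of Borel and Serre, these $K$-points form finitely many orbits. So we may move $\tilde\theta$ into one of finitely many such subspaces. On each of them the eigenvalues are linear coordinates over $\overline K$. Hence $\tilde\theta$ is bounded, and we apply~\eqref{eq:move}.
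\end{proof}

For the rest of the section $v$ is finite, with $q_v$ odd and $q_v>2n$. We write $\cO$, $\pi$ and $\F$ for the valuation ring, a uniformiser and the residue field. Let $f\in\cB^0(K)$ have coefficients in $\cO$.

\begin{definition}
Let $\alpha$ be split, with model $y\in Y(K)$. Let $I_v(\alpha)$ be the number of cosets $G(\cO)\gamma$ with $\gamma y\in E(\cO)$, and let $I'_v(\alpha)$ be the number with $\gamma y\in\pi E(\cO)$. Both numbers are $0$ if $\alpha$ is not split. We put $w_v=I_v+4^gI'_v$. A coset is {\em degenerate} if $\gamma y$ mod $\pi$ lies in $Z$.
\end{definition}

If $f_n$ is a unit then $I_v(\alpha)$ counts the homothety classes of $x$-stable lattices in $R(h,a)$ that are self-dual for some multiple of the form. The existence of such a lattice forces $\alpha$ to be split, since $R(h,a)$ has trivial discriminant.

For $r\in\cO$, the passage from $\theta$ to $\tilde\theta$ is given by an element of $\SL_2(\cO)$. It replaces $f$ by $\tilde f=x^nf(r+1/x)$. Since $\tilde f'(\tilde\theta)=-\tilde\theta^{n-2}f'(\theta)$, it does not change the class of $a$ in $L^\times/K^\times L^{\times2}$. So for primitive $f$ we may assume that $f_n$ is a unit.

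Let $U$ be a quadratic space with a self-adjoint action of $x$. We call $U$ {\em good} if it has an $x$-stable self-dual lattice.

\begin{lemma}\label{lem:lattice}
\begin{enumerate}
\item If $U_1\perp U_2$ and $U_2$ are good then $U_1$ is good.
\item Let $\Lambda\subset U$ be $x$-stable and self-dual. If $\Lambda/\pi\Lambda$ has an $x$-stable isotropic subspace of half the dimension, then $U$ is still good after multiplying the form by $\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\Lambda$ and $\Lambda_2$ be the given lattices. The projection of $\Lambda\cap(U_1+\Lambda_2)$ to $U_1$ equals $U_1\cap(\Lambda+\Lambda_2)$, and these two descriptions are dual to each other. (ii) The preimage of the subspace is self-dual for $\pi^{-1}$ times the form.
\end{proof}

The next theorem shows that when some soluble classes have no integral model, the others make up for them by having several.

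\begin{theorem}\label{thm:min}
Put $W'_v=0$ if $\pi\mid f$, and $W'_v=W_v^0$ otherwise. Let $e_v=[W_v:W'_v]$. Then $w_v(\alpha)\geqslant e_v$ for all $\alpha\in W'_v$. Moreover $e_v\leqslant4^g$, and $e_v=1$ unless $f$ mod $\pi$ is a constant times a square.
\end{theorem}

\begin{proof}
The bound $e_v\leqslant4^g$ follows from (F3). Suppose $f$ mod $\pi$ is not a constant times a square. Then the reduction of $C_f$ is geometrically integral, so it has smooth points over all large extensions of $\F$. Hence $C_f$ has a point of odd degree, and $e_v=1$.

Let $f$ be primitive and $\alpha\in W_v^0$. Take $a$ as in Lemma~\ref{lem:div}. As $q_v>2n$, there is an $r\in\cO$ at which both $f$ and a primitive multiple of $a$ take unit values. After changing coordinates we may therefore assume that $f_n$ is a unit and $a\in\cO[x]$ is monic. Then $R(ah,1)$ and $R(a,f_n)$ are good. By~\eqref{eq:glue} and Lemma~\ref{lem:lattice}(i), so is $R(h,a)$. Thus $I_v(\alpha)\geqslant1$.

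Suppose also that $e_v=2$. Then $C_f$ has no point of odd degree. So $h\equiv p^2\pmod\pi$ for some $p$, and all irreducible factors of $a$ have even degree. Each of these factors reduces to a power of an irreducible polynomial. Hence $a\equiv s^2t\pmod\pi$, where $t$ is squarefree and has only factors of even degree. Choose $\xi\in\F[x]$ with $\xi^2\equiv f_n\pmod t$. Consider the standard lattices in
\[ R(ah,1)\perp R(a,-1)\qquad\text{and}\qquad R(a,f_n)\perp R(a,-1). \]
Their reductions contain the $x$-stable isotropic subspaces
\[ \{(pu,u)\}\qquad\text{and}\qquad\{(su,su'):u'\equiv\xi u\bmod t\}, \]
of dimensions $3n/2$ and $n$. By Lemma~\ref{lem:lattice}(ii), both spaces are good after multiplying by $\pi$. So $R(h,\pi a)$ is good, by~\eqref{eq:glue} and Lemma~\ref{lem:lattice}(i). The resulting lattice is not homothetic to the first one, and so $I_v(\alpha)\geqslant2$.

Finally let $f=\pi^jf_1$ with $f_1$ primitive and $j\geqslant1$. Then $y_f=\pi^jy_{f_1}$, so $I'_v(0)\geqslant1$ by the primitive case.
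\end{proof}

For the lower bound we need $I_v$ exactly when the reduction is mild.

\begin{lemma}\label{lem:node}
Suppose $f$ is primitive, and its reduction has at least $n-1$ distinct roots as a binary form. (This is automatic if $v(\Delta)\leqslant1$.)
\begin{enumerate}
\item If $v(\Delta)\leqslant1$ then $I_v=1_{W_v}$.
\item If $v(\Delta)=2$ then $I_v=1_{W^1}+1_{W^2}$, where the subgroups $W^1$ and $W^2$ are their own annihilators. Their intersection contains $c$ and has index $2$ in each. If $I_v(\alpha)=1$ then the corresponding coset is degenerate. If $\alpha\in W^1+W^2$ and $Q(\alpha)=0$ then $\alpha\in W^1\cup W^2$.
\item If $v(\Delta)\geqslant3$ then at least a third of the cosets counted by $I_v(\alpha)$ are degenerate.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $f_n$ is a unit and $h=h_1h_2$, where the factors are coprime mod $\pi$ and $h_1$ is separable mod $\pi$. We may further assume that either $h_2=1$, or $h_2=x^2-D$ with $v(D)=v(\Delta)>0$. Write $L=L_1\times L_2$ and $a=(a_1,a_2)$ accordingly. Every $x$-stable lattice decomposes in the same way. Since $L_1\neq0$ is unramified, $I_v(\alpha)=0$ unless we can scale $a$ so that $a_1$ is a unit times a square. In that case $I_v(\alpha)$ is the number of $x$-stable self-dual lattices in $R(h_2,a_2)$.

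If $v(\Delta)\leqslant1$ then $\cO[x]/(h)$ is a maximal order. So $I_v$ is the indicator function of the subgroup of classes represented by units. This subgroup contains $W_v$ by Theorem~\ref{thm:min}. It consists of split classes, so it is isotropic by (F2). Now (F3) gives (i).

Let $v(\Delta)\geqslant2$ and put $\cO'=\cO[x]/(h_2)$. An $x$-stable lattice in $L_2$ is either free over $\cO'$ or stable under $x/\pi$. The second kind gives a degenerate coset. A free self-dual lattice exists if and only if $a_2\in\cO^\times L_2^{\times2}$. The number of these is then the order of the $2$-torsion in $L_2^\times/\cO'^\times$. This is at most $2$, with equality if $L_2$ is unramified. If $v(\Delta)\geqslant3$ and $a_2\in\cO^\times$, then the lattice with basis $\pi,x/\pi$ is self-dual and stable under $x/\pi$. This proves (iii).

If $v(\Delta)=2$ then $x/\pi$ generates the maximal order $\cO_2$ of the unramified algebra $L_2$. A self-dual lattice stable under $x/\pi$ exists if and only if $a_2\in\pi\cO_2^\times L_2^{\times2}$, and it is then unique. Consider the group of $\alpha$ with $a_1$ a unit and $a_2\in\pi^{\mathbb Z}\cO_2^\times$. It maps to
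\[ \pi^{\mathbb Z}\cO_2^\times L_2^{\times2}/\cO^\times L_2^{\times2}=\{1,u,\pi,\pi u\}. \]
The map is onto, because we can choose $a_1$ to make the norm of $a$ a square. On the four fibres $I_v$ takes the values $2,0,1,1$. Let $W^1$ and $W^2$ be the preimages of $\{1,\pi\}$ and $\{1,\pi u\}$. They are isotropic by (F2), and their union contains the group $W_v$ by Theorem~\ref{thm:min}. So one of them equals $W_v$, and both are their own annihilators. Hence classes above $\pi$ and $\pi u$ pair non-trivially, and (F2) shows that $Q\ne0$ on the fibre above $u$. Finally $c$ is represented by $a=1$.
\end{proof}

\section{Weights and the cusp}\label{sec:weights}

In this section we fix $\beta$ and omit it from the notation. For $y\in Y(\A)$ put $\Ht(y)=\prod_v\|y\|_v$. Positive real numbers act on $Y(\A)$ at the archimedean places.

\begin{lemma}\label{lem:equi}
If $\phi\in C_c(Y(\A))$ then $X^{-d(n+1)}\sum_{y\in Y(k)}\phi(y/X)\to\int\phi\,dy$.
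\end{lemma}

\begin{proof}
The point $y_0=\bigwedge_i(e_i,0)$ is fixed by $G$, so it is rational on every twist. Its stabiliser in $H$ is $P=M\ltimes N$, where $N$ is a vector group and $M=\SL_1(\mathcal A)$ for a central simple algebra $\mathcal A$. Over a field $K$, the $H(K)$-orbits on $Y(K)$ are those of the points $ty_0$ with $t\in K^\times/\operatorname{Nrd}(\mathcal A_K^\times)$. By the Hasse--Schilling norm theorem, the $H(k)$-orbits on $Y(k)$ correspond bijectively to the finitely many $H(\A)$-orbits on $Y(\A)$. So it suffices to treat one orbit, say that of $y_0$.

Let $a_X\in H(k\otimes\mathbb R)$ act on $V\oplus V$ by $(X^{1/n},X^{-1/n})$. Then $a_Xy_0=Xy_0$, and $N(k\otimes\mathbb R)$ is the expanding horospherical subgroup of this flow. For an integrable function $\Phi\geqslant0$ on $H(\A)/N(\A)M(k)$ put
\[ \Theta_X(\gamma)=X^{-d(n+1)}\sum_{\eta\in H(k)/P(k)}\Phi(\gamma\eta a_X^{-1}). \]
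Let $\psi\in C_c(H(\A)/H(k))$ be invariant under a compact open subgroup of the finite adelic points. Unfolding gives
\[ \int\psi\,\Theta_X=\int\Phi(\gamma)\int_{N(\A)/N(k)}\psi(\gamma a_Xu)\,du\,d\gamma. \]
The group $H$ is simply connected, absolutely almost simple and isotropic. So the flow is mixing, by strong approximation and the Howe--Moore theorem. For a mixing flow, the translates of an absolutely continuous measure on an expanding horospherical orbit equidistribute \cite[Section~2.2]{KM}. Since $H$ has Tamagawa number $1$, the inner integral tends to $\int\psi$. Hence $\int\psi\,\Theta_X\to\int\psi\int\Phi$.

Now suppose that $\Phi$ is continuous with compact support, or that $\Phi(\gamma)=\phi(\gamma y_0)$. Apply this to the supremum and the infimum of the left translates of $\Phi$ by a small neighbourhood of $1$, with $\psi$ supported near the identity coset. We get $\Theta_X(1)\to\int\Phi$. In the second case $\int\Phi$ is the integral of $\phi$ over the orbit, as $M$ has Tamagawa number $1$.
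\end{proof}

Comparing the two choices of $\Phi$ gives the following when $\beta=1$.
\begin{itemize}
\item[($*$)] Let $\Omega\subset Y(\A)$ be compact and $\eps>0$. There is a compact set $\Omega'\subset H(\A)$ such that, for large $X$, all but $\eps X^{d(n+1)}$ of the points $y\in Y(k)\cap X\Omega$ have the form $\eta y_0$ with $\eta\in H(k)\cap\Omega'a_XN(\A)$.
\end{itemize}

The set $\{\frac12\leqslant\Ht\leqslant1\}\subset Y(\A)$ is compact modulo $k^\times$, and $\Ht\geqslant1$ on $Y(k)$. So for any $\beta$ the lemma gives
\begin{equation}\label{eq:count}
\#\{[y]\in\PY(k):\Ht(y)\leqslant B\}\ll B^{n+1}\qquad\text{for all }B>0.
\end{equation}

Let $A'$ be a maximal split torus of $H/\mu_2$. A real cocharacter $\lambda$ of $A'$ gives an element $e^\lambda$, placed diagonally at the archimedean places. Let $|\lambda|$ be its largest weight on $V\oplus V$. Among the finitely many minimal parabolic subgroups containing $A'$, choose one whose unipotent radical $U$ has all $\lambda$-weights at most $0$. By the Bruhat decomposition, $\PY(k)$ is a finite union of cells $U(k)[y_w]$, where $[y_w]$ is fixed by $A'$. Let $\tau_1,\dots,\tau_n$ be the weights of $\lambda$ on $\cL_{y_w}$, and put
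\[ \omega_w(\lambda)=\sum_{i\leqslant j}\max(-\tau_i-\tau_j,0). \]
The tangent space at $[y_w]$ has weights $-\tau_i-\tau_j$ for $i\leqslant j$. So $\omega_w(\lambda)=0$ for the open cell.

\begin{lemma}\label{lem:cell}
The number of $[y]\in U(k)[y_w]$ with $\Ht(e^\lambda y)\leqslant B$ is $O(e^{d\omega_w(\lambda)}B^{n+1})$. If $\beta=1$ and the cell is not open, then it is also $O(e^{C|\lambda|}B^{n+1/2})$ for some constant $C$.
\end{lemma}

\begin{proof}
Let $U_w\subset U$ be the usual $A'$-stable subgroup acting simply transitively on the cell. Put $V_w(B)=\vol\{u\in U_w(\A):\Ht(uy_w)\leqslant B\}$. If $u$ lies in a fixed bounded fundamental domain for $U_w(\A)/U_w(k)$, then $e^\lambda ue^{-\lambda}$ is bounded. So it changes heights by a bounded factor. Our count is therefore at most
\[ \vol\{u:\Ht(e^\lambda uy_w)\leqslant CB\}=e^{d\kappa}\,V_w\bigl(CBe^{-d\sum\tau_i}\bigr), \]
where $-\kappa$ is the sum of the weights on $\Lie U_w$. The opposite comparison, taken at $\lambda=0$, gives $V_w(B)\ll B^{n+1}$ by~\eqref{eq:count}. The first claim follows, since
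\[ \kappa\leqslant\sum_{i\leqslant j}\max(\tau_i+\tau_j,0)=(n+1)\sum_i\tau_i+\omega_w(\lambda). \]

Now let $\beta=1$. By the Gindikin--Karpelevich formula \cite{La}, the integral $\int_{U_w(\A)}\Ht(uy_w)^{-s}du$ converges if $(s-n,\dots,s-1)$ has pairing greater than $1$ with the coroot of every root inverted by $w$. These roots are among the $e_i+e_j$ with $i\leqslant j$, and the highest root $2e_1$ occurs only for the open cell. For the other cells we may therefore take $s=n+\frac12$, and so $V_w(B)\ll B^{n+1/2}$.
\end{proof}

\begin{theorem}\label{thm:cusp}
There is an integrable function $\nu$ on $G(\A)/G(k)$ such that, for all $\gamma\in G(\A)$ and $B>0$,
\[ \#\{[y]\in\PY(k):y\text{ admissible},\ \Ht(\gamma y)\leqslant B\}\leqslant\nu(\gamma)B^{n+1}. \]
\end{theorem}

\begin{proof}
Let $\nu$ be the smallest function for which this holds. Let $A$ be a maximal split torus of $G$, and choose $A'\supset A$. For a real cocharacter $\lambda$ of $A$, let $\Pi(\lambda)$ be the sum of its positive weights on $\Lie G=\wedge^2V$. By reduction theory there is a compact set $\Omega\subset G(\A)$ with
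\[ \int\nu\ll\int\sup_{\gamma\in\Omega}\nu(\gamma e^\lambda)\,e^{-d\Pi(\lambda)}d\lambda\ll\int\nu(e^\lambda)\,e^{-d\Pi(\lambda)}d\lambda. \]
By Lemma~\ref{lem:cell} it suffices to show that $\omega_w(\lambda)\leqslant\Pi(\lambda)-|\lambda|$ whenever the cell contains an admissible point $y$.

For $s>0$, let $F_s\subset V\otimes\overline k$ be the sum of the weight spaces with weight at most $-s$. It is isotropic, and stable under the twisted Galois action. Put $j=\dim F_s$ and $l=\#\{i:\tau_i\leqslant-s\}$. Since $\cL_{y_w}$ is Lagrangian, exactly $n-2j$ of the $\tau_i$ satisfy $|\tau_i|<s$.

Write each weight as $\tau=\int_0^\infty\operatorname{sign}(\tau)1_{|\tau|\geqslant s}\,ds$. For a sum of two weights the integrand never changes sign. Therefore
\[ \omega_w(\lambda)=\int_0^{|\lambda|}\bigl(l(l+1)+l(n-2j)\bigr)ds,\qquad
\Pi(\lambda)=\int_0^{|\lambda|}\bigl(j(j-1)+j(n-2j)\bigr)ds. \]
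As $U$ preserves $F_s\oplus F_s$, we have $l=\dim\cL_y\cap(F_s\oplus F_s)$. By Lemma~\ref{lem:adm} we have $l\leqslant j-1$, and $l\leqslant j-2$ when $n=2j$. So the second integrand exceeds the first by at least $1$.
\end{proof}

\section{Two sieve estimates}\label{sec:sieve}

We need Ekedahl's sieve on the split Lagrangian Grassmannian.

\begin{theorem}\label{thm:sieve}
Let $\beta=1$. Let $Z'\subset\PY$ be closed of codimension at least $2$, and let $\Omega\subset Y(\A)$ be compact. Let $N(z,X)$ be the number of $y\in Y(k)\cap X\Omega$ such that $[y]$ reduces into $Z'$ at some $v$ with $q_v>z$. Then
\[ \lim_{z\to\infty}\limsup_{X\to\infty}X^{-d(n+1)}N(z,X)=0. \]
\end{theorem}

\begin{proof}
Put $B=X^d$. Each point of $\PY(k)$ has $O(1)$ representatives in $X\Omega$.

\smallskip\noindent{\em Small primes.} Fix a point of $\PY$ over the residue field at $v$, and write $q=q_v$. Some $H(\cO_v)$-conjugate $\gamma$ of the similitude $(u,u')\mapsto(\pi u,u')$, viewed in $(H/\mu_2)(k_v)$, satisfies $\Ht(\gamma y)=q^{-m}\Ht(y)$ for all $y$ reducing to this point. By reduction theory $\gamma=\gamma_1e^\lambda\gamma_0$, with $\gamma_1$ bounded and $\gamma_0$ rational. Since $\Ht(\gamma y)\geqslant q^{-m}$ on all of $Y(k)$, testing on weight vectors gives $|\lambda|\ll\log q$. By Lemma~\ref{lem:cell}, the residue class contains
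\[ O\bigl(q^{-m(n+1)}B^{n+1}+q^CB^{n+1/2}\bigr) \]
of our points. As $\dim\PY=m(n+1)$, there are $O(q^{m(n+1)-2})$ residue classes in $Z'$. So for a small fixed $\delta>0$, the places with $z<q_v\leqslant B^\delta$ contribute $O(B^{n+1}/z)+o(B^{n+1})$.

\smallskip\noindent{\em Large primes.} By induction on $\dim Z'$, we need only count the $y$ that reduce to a smooth point of $Z'$ at some $v$ with $q_v>B^\delta$. By ($*$) we may assume $y=\eta y_0$ with $\eta\in H(k)\cap\Omega'a_XN(\A)$.

The Lagrangians containing a given isotropic $(n-1)$-space form a line in $\PY$. Let $\mathcal I$ be the isotropic Grassmannian parametrising these lines. The lines through $[y_0]$ have as tangent vectors the symmetric matrices of rank one. Fix finitely many of them, say $\ell_i$, whose tangent vectors span. Each $\ell_i$ is preserved by $N$, and $\eta\in H(\cO_v)N(k_v)$ for large $q_v$. So at least one of the lines $\ell=\eta\ell_i$ is not contained in $Z'$ mod $v$. It meets $Z'$ mod $v$ in $O(1)$ points.

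The $(n-1)$-space defining $\ell$ has height $\asymp B^{(n-1)/n}$. The variety $\mathcal I$ has Picard rank $1$ and index $n+2$. So it has $O(t^{n+2})$ rational points of height at most $t$, of which $o(t^{n+2})$ lie on any given proper subvariety \cite{FMT,Pe}. In particular $O(B^{n+1-2/n})$ lines $\ell$ occur.

The plane in $E$ above $\ell$ has height $\asymp B^{2-2/n}$. Our points in this plane have size $O(X)$, and lie in a lattice of covolume $\asymp B^{2-2/n}$. Fixing $[y]$ mod $v$ confines them to a sublattice of index $q_v$. Either the points in this sublattice are all proportional, or it has a $\mathbb Z$-basis of size $O(X)$. So there are $O(1+B^{2/n}/q_v)$ of them. In the same way $\ell$ carries $O(B^{2/n})$ points in all.

The lines meeting $Z'$ form a proper closed subset of $\mathcal I$. Choose a non-zero form $\mathcal R$ on $\mathcal I$ that vanishes on this subset. The lines with $\mathcal R(\ell)=0$ contribute $o(B^{n+1})$. For any other line, $v$ divides $\mathcal R(\ell)$, which leaves $O(1)$ places with $q_v>B^\delta$. These lines contribute
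\[ O\bigl(B^{n+1-2/n}(1+B^{2/n-\delta})\bigr)=o(B^{n+1}).\qedhere \]
\end{proof}

From now on $T$ is a finite set of places. It contains the places above $2$ and $\infty$, those with $q_v\leqslant2n$, and those with $\Sigma_v\ne\cB(\cO_v)$. We write $\eps_T$ for any quantity that tends to $0$ as $T$ increases. Put $e(f)=\prod_{v\notin T}e_v$.

\begin{lemma}\label{lem:e}
In each family $\Sigma^S$, the $f$ with $e(f)=1$ have lower density at least $1-\eps_T$, uniformly in $S$. In $\Sigma$ we have $\limsup\Avg_Xe(f)\leqslant1+\eps_T$.
\end{lemma}

\begin{proof}
Let $\fd$ be the product of the primes outside $T$ at which $f$ reduces to a constant times a square. This is a condition of codimension $g+1\geqslant2$. By Ekedahl's sieve (see \cite{Ek}, and \cite[Section~3]{BBL} for number fields), the density of $\fd=1$ is the product of the local densities $1-O(q_v^{-2})$ over $v\notin T$. This gives the first claim.

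Let $\omega(\fd)$ be the number of prime factors of $\fd$. Then $e(f)\leqslant4^{g\omega(\fd)}$. By Cauchy--Schwarz, it remains to bound the average of $16^{g\omega(\fd)}$ independently of $T$. We use a standard device of van der Corput and Landreau \cite{Lan}. Since $\fd\mid\Delta(f)$, only $O(1)$ primes dividing $\fd$ have norm above $X^{1/2}$. The others can be grouped into $O(1)$ ideals of norm at most $X$. Hence, for a constant $C$,
\[ 16^{g\omega(\fd)}\ll\sum_{\fa\mid\fd,\ \mathrm N\fa\leqslant X}C^{\omega(\fa)}. \]
For $\mathrm N\fa\leqslant X$, the proportion of $f$ with $\fa\mid\fd$ is $O(C^{\omega(\fa)}/\mathrm N\fa^2)$. The resulting series converges.
\end{proof}

\section{Completion of the proof}\label{sec:proof}

\subsection*{Unfolding}
For each $v\in T$ let $A_v(f)\subset H^1(k_v,J_f[2])$ be a subset that is locally constant in $f$. Put
\[ N_A(f)=\sum_\alpha\prod_{v\notin T}w_v(\alpha), \]
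where $\alpha$ runs over the non-distinguished classes in $H^1(k,J_f[2])$ with $\alpha_v\in A_v$ for all $v\in T$. Put also
\[ \fm(A)=\sum_{\chi\in\Xi}\ \prod_{v\in T}\frac1{\vol(\Sigma_v)}\int_{\Sigma_v}\frac1{\#W_v}\sum_{\alpha\in A_v}\exp\bigl(2\pi i\inv_v\chi(\alpha)\bigr)\,df. \]

\begin{lemma}\label{lem:upper}
We have $\limsup\Avg_X\bigl(N_A(f)/\#J_f[2](k)\bigr)\leqslant(1+\eps_T)\fm(A)$, where $\eps_T$ does not depend on $\Sigma$ or $A$.
\end{lemma}

\begin{proof}
The classes that contribute map to the finitely many $\beta\in H^1(k,G)$ that are trivial outside $T$. Fix such a $\beta$. We construct a function $\phi=\prod\phi_v$ on $Y_\beta(\A)$.

For $v\notin T$ trivialise $\beta$, integrally for almost all $v$, and put
\[ \phi_v=\bigl(1_{E(\cO_v)}+4^g1_{\pi E(\cO_v)}\bigr)/\vol G(\cO_v). \]
Its orbital integrals are the numbers $w_v(\alpha)$. Over $\F_q$ the cone $Y$ has $(q-1)\prod_{i=1}^n(q^i+1)$ points, and $G$ is semisimple. So $\int\phi_v=1+O(q_v^{-2})$.

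For $v\in T$, let $\psi\geqslant0$ be continuous with compact support on $E_\beta(k_v)$, and equal to $1$ on a large ball. Its orbital integral is continuous on the set of models, since the action there is proper. By Lemma~\ref{lem:crude}, this integral is bounded away from $0$ on the models for $f\in\Sigma_v$. On those with class in $A_v$, let $\phi_v$ be $\psi$ divided by its orbital integral. Elsewhere put $\phi_v=0$. Then $\phi_v$ is bounded, has bounded support, and is continuous almost everywhere. By~\eqref{eq:jac} and (F3),
\[ \int\phi_v=|2|_v^{-g}\vol(\Sigma_v)\,p_v(\beta), \]
where $p_v(\beta)$ is the mean over $\Sigma_v$ of $\#\{\alpha\in A_v:\alpha\mapsto\beta\}/\#W_v$. The factors $|2|_v$ have product $1$.

The contribution of $\beta$ to $\sum_{f\in\cF(X)}N_A(f)/\#J_f[2](k)$ is exactly
\begin{equation}\label{eq:unfold}
\int_{G_\beta(\A)/G_\beta(k)}\ \sum_{y\text{ admissible}}\phi(\gamma y/X)\,d\gamma.
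\end{equation}
To pass to the limit we bound the integrand. The number of $t\in k^\times$ with $|t|_v\leqslant r_v$ for all $v$ is $O(\prod r_v)$, and is $0$ if $\prod r_v<1$. Expanding the product defining $\phi$ gives
\[ \sum_{t\in k^\times}\phi(ty)\ll\sum_\fa\frac{4^{g\omega(\fa)}}{(\mathrm N\fa\,\Ht y)^2}\ll(\Ht y)^{-2}. \]
Theorem~\ref{thm:cusp} and dyadic summation now give, for all $r>0$,
\begin{equation}\label{eq:dom}
X^{-d(n+1)}\sum_{\substack{y\text{ admissible}\\ \Ht(\gamma y/X)\leqslant r}}\phi(\gamma y/X)\ll r^{n-1}\nu(\gamma).
\end{equation}
The height is bounded on the support of $\phi$, so this provides an integrable majorant. The part of the support with $\Ht\geqslant r$ is compact, and there Lemma~\ref{lem:equi} applies. The group $G_\beta$ is an inner form of a split adjoint group with fundamental group of order $4$, so its Tamagawa number is $4$ \cite{Sa,Ko}. By the reverse Fatou lemma, \eqref{eq:unfold} is at most $(4\int\phi+o(1))X^{d(n+1)}$.

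Thus $\beta$ contributes at most $4(1+\eps_T)\prod_{v\in T}p_v(\beta)$ to the limit superior. By the Hasse principle for adjoint groups, $\beta$ is determined by $(\beta_v)_{v\in T}$. By reciprocity, $\sum_{v\in T}\inv_v\chi(\beta_v)=0$ for all $\chi\in\Xi$. By orthogonality of characters, the sum of $4\prod p_v(\beta_v)$ over all tuples with this property is $\fm(A)$.
\end{proof}

We evaluate $\fm$ in the family $\Sigma^S$, writing $s=\#S$. If $S=\emptyset$ then all classes in $W_v$ are split for $v\in T$, by Lemma~\ref{lem:div}. So $\fm(W)=4$. If $S\ne\emptyset$ then $g$ is odd, and
\begin{equation}\label{eq:mass}
\fm(W)=2,\qquad\fm(W^+)\leqslant2^s+2.
\end{equation}
Indeed, by Lemma~\ref{lem:Q} the characters $0,b,Q,Q+b$ contribute $1,0,1,0$ to $\fm(W)$. The first two contribute $2^s$ and $0$ to $\fm(W^+)$. For $v\in S$, each of the last two is a non-degenerate quadratic form on the $\F_2$-plane $W_v^+/W_v^0$, by (F2). Its Gauss sum is $\pm2$, so each of these characters contributes $\pm1$.

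\subsection*{The upper bound}
Let $\Sel'(f)$ be the group of $\alpha\in\Sel(f)$ with $\alpha_v\in W'_v$ for all $v\notin T$. It has index at most $e(f)$. By Theorem~\ref{thm:min}, each of its non-distinguished elements contributes at least $e(f)$ to $N_W(f)$. If $S\ne\emptyset$ then $c\notin\Sel(f)$. So for $f$ in $\Sigma^S$,
\[ \#\Sel(f)\leqslant N_W(f)+\begin{cases}2e(f)&\text{if }S=\emptyset,\\ e(f)&\text{if }S\ne\emptyset.\end{cases} \]
The part $\Sigma^\emptyset$ has relative volume $\prod_{v\in T}\rho_v$. (Parts of measure zero may be enlarged to families of arbitrarily small volume.) Lemmas~\ref{lem:e} and~\ref{lem:upper} give, on letting $T$ increase,
\begin{equation}\label{eq:ub}
\limsup\Avg_X\frac{\#\Sel(f)}{\#J_f[2](k)}\leqslant3+3\rho(\Sigma).
\end{equation}

If $f$ has Galois group $S_n$ then $J_f[2](k)=0$ and $c\ne0$. Any proper subgroup of $S_n$ misses a cycle type, which then never occurs as the factorisation type of $f$ at a good prime. So the remaining $f$ lie in finitely many families of arbitrarily small total volume. Applying~\eqref{eq:ub} to these families shows that they contribute $o(1)$ to $\Avg_X\#\Sel(f)$. This proves the upper bound in Theorem~\ref{thm:main}.

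\subsection*{Removing square factors}
Let $\Sel^0(f)\subset\Sel(f)\subset\Sel^+(f)$ be the groups obtained on replacing $W_v$ by $W_v^0$ and by $W_v^+$ at the places $v\in T$.

\begin{lemma}\label{lem:lower}
Let $N^0(f)$ be the number of non-distinguished elements of $\Sel^0(f)$ if $v(\Delta)\leqslant1$ for all $v\notin T$, and $0$ otherwise. In the family $\Sigma^S$ we have $\liminf\Avg_XN^0(f)\geqslant2^{2-s}(1-\eps_T)$, uniformly in $S$.
\end{lemma}

\begin{proof}
We use~\eqref{eq:unfold} with $\beta=1$ and $A_v=W_v^0$, whose elements are split. We make two changes to $\phi_v$ for $v\notin T$. We omit the term with $4^g$, and for $q_v\leqslant z$ we restrict to $v(\Delta)\leqslant1$. We still have $\int\phi_v=1+O(q_v^{-2})$.

For fixed $\gamma$, the non-admissible points are negligible in Lemma~\ref{lem:equi}. Indeed the points that are not models lie in a closed null set. A distinguished class is distinguished at every $v$. When $f$ splits into distinct linear factors mod $v$, this excludes at least half of the $4^g$ classes in $W_v$. So at each large $v$ it removes a fixed proportion of $\int\phi_v$. Fatou's lemma now shows that~\eqref{eq:unfold} is at least
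\[ \bigl(2^{2-s}(1-\eps_T)+o(1)\bigr)\#\cF(X). \]

If $v(\Delta)\leqslant1$ for all $v\notin T$, then $f$ contributes at most $N^0(f)$ by Lemma~\ref{lem:node}(i). It remains to show that the other $f$ contribute a proportion that tends to $0$ as $z\to\infty$, with $T$ fixed. Such an $f$ has $v(\Delta)\geqslant2$ for some $v\notin T$, and all these places have $q_v>z$.

Consider the pairs consisting of a split non-distinguished class $\alpha\in H^1(k,J_f[2])$ and a choice, for every $v\notin T$, of a coset counted by $I_v(\alpha)$. Let $\mathcal N(f)$ be their number. Then $f$ contributes at most $\mathcal N(f)/\#J_f[2](k)$. Let $\mathcal N_z(f)$ count the pairs with a degenerate coset at some $q_v>z$. We have
\[ \lim_{z\to\infty}\limsup_{X\to\infty}\Avg_X\frac{\mathcal N_z(f)}{\#J_f[2](k)}=0. \]
To see this, unfold as in~\eqref{eq:unfold} with $A_v$ the set of all split classes. For each $\gamma$, apply Theorem~\ref{thm:sieve} to $Z$ on the part where $\Ht\geqslant r$, and~\eqref{eq:dom} on the rest. Then integrate, using the majorant $\nu$.

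So it suffices to prove that $\mathcal N(f)\ll_T\mathcal N_z(f)$ for our $f$. If the hypothesis of Lemma~\ref{lem:node} fails at some $v\notin T$ then $\mathcal N=\mathcal N_z$. If it holds, and $v(\Delta)\geqslant3$ for some $v\notin T$, then $\mathcal N\leqslant3\mathcal N_z$ by part (iii).

Otherwise each $I_v$ is a sum of one or two indicator functions of subgroups. Each of these subgroups consists of split classes and is its own annihilator. Fix $v_0\notin T$ with $v_0(\Delta)=2$, and choose one such subgroup at every other place outside $T$. At $v\in T$ take the subgroup $W_v(h)$, using $J_h[2]=J_f[2]$. Its elements are split by Lemma~\ref{lem:div}, because $C_h$ has a rational point. Let $\Gamma$ and $\Gamma_0$ be the groups of global classes that satisfy these conditions, and at $v_0$ lie in $W^1+W^2$ and in $W^1\cap W^2$ respectively.

By Poitou--Tate duality, in the form of the Greenberg--Wiles formula, $[\Gamma:\Gamma_0]=2$. If $\alpha\in\Gamma$ then $Q(\alpha)$ vanishes away from $v_0$, and so also at $v_0$ by reciprocity. By Lemma~\ref{lem:node}(ii), every $\alpha\in\Gamma\setminus\Gamma_0$ is therefore non-distinguished and has a degenerate coset at $v_0$. It is split by the Hasse principle. Summing over the choices of subgroups gives $\mathcal N_z(f)\geqslant\frac12\sum\#\Gamma$. Dropping the conditions at $T$ enlarges $\Gamma$ by a factor $O_T(1)$, so $\mathcal N(f)\ll_T\sum\#\Gamma$.
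\end{proof}

\subsection*{The lower bound}
We work in $\Sigma^S$, and keep only those $f$ with Galois group $S_n$ and $e(f)=1$. They have lower density at least $1-\eps_T$. Lemma~\ref{lem:lower} remains true for them, since the $f$ that it counts have $e(f)=1$, and smaller Galois groups contribute $o(1)$. For these $f$ and all $v\notin T$, we have $c\in W_v$ and $w_v\geqslant1$ on $W_v$.

If $S=\emptyset$ then $\Sel(f)$ contains two distinguished elements. By Lemma~\ref{lem:lower},
\[ \liminf\Avg_X\#\Sel(f)\geqslant6(1-\eps_T). \]

If $S\ne\emptyset$ then the Greenberg--Wiles formula gives $\#\Sel^+=2^s\#\Sel^0$. Hence
\[ \#\Sel=2^s\#\Sel^0-\#(\Sel^+\setminus\Sel). \]
By Lemma~\ref{lem:lower}, the first term contributes at least $(2^s+4)(1-\eps_T)$ to the limit. The set $\Sel^+\setminus\Sel$ has one distinguished element, namely $c$. To bound the others, apply Lemma~\ref{lem:upper} to each non-trivial coset of $\prod_{v\in T}W_v$ in $\prod_{v\in T}W^+_v$. By~\eqref{eq:mass} they contribute at most
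\[ (1+\eps_T)\bigl(\fm(W^+)-\fm(W)\bigr)\leqslant2^s(1+\eps_T). \]
Therefore $\liminf\Avg_X\#\Sel(f)\geqslant3-2^s\eps_T$.

Finally we sum over $S$, weighting each $\Sigma^S$ by its relative volume. The mean of $2^s$ is $\prod_{v\in T}(2-\rho_v)$, which stays bounded as $T$ increases. So in $\Sigma$ the limit inferior is at least $3+3\rho(\Sigma)$. This completes the proof of Theorem~\ref{thm:main}. \qed

\begin{thebibliography}{KMR}

\bibitem[Am]{Am} S.A. Amitsur, Generic splitting fields of central simple algebras, {\em Ann. of Math.} {\bf 62} (1955), 8--43.

\bibitem[Bh]{Bh} M. Bhargava, {\em The geometric sieve and the density of squarefree values of invariant polynomials}, arXiv:1402.0031.

\bibitem[BG]{BG} M. Bhargava and B.H. Gross, The average size of the 2-Selmer group of Jacobians of hyperelliptic curves having a rational Weierstrass point, in {\em Automorphic representations and $L$-functions}, Tata Inst. Fund. Res., 2013, 23--91.

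\bibitem[BS]{BS} M. Bhargava and A. Shankar, Binary quartic forms having bounded invariants, and the boundedness of the average rank of elliptic curves, {\em Ann. of Math.} {\bf 181} (2015), 191--242.

\bibitem[BSS]{BSS} M. Bhargava, A. Shankar and A. Swaminathan, {\em The second moment of the size of the 2-Selmer group of elliptic curves}, arXiv:2110.09063.

\bibitem[BSW]{BSW} M. Bhargava, A. Shankar and X. Wang, {\em Geometry-of-numbers methods over global fields II: Coregular representations}, arXiv:2604.16978.

\bibitem[BBL]{BBL} M. Bright, T.D. Browning and D. Loughran, Failures of weak approximation in families, {\em Compos. Math.} {\bf 152} (2016), 1435--1475.

\bibitem[Ek]{Ek} T. Ekedahl, An infinite version of the Chinese remainder theorem, {\em Comment. Math. Univ. St. Paul.} {\bf 40} (1991), 53--59.

\bibitem[EM]{EM} A. Eskin and C. McMullen, Mixing, counting, and equidistribution in Lie groups, {\em Duke Math. J.} {\bf 71} (1993), 181--209.

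\bibitem[FL]{FL} T. Fisher and M. Liu, {\em Minimisation of 2-coverings of genus 2 Jacobians}, arXiv preprint, 2023.

\bibitem[FMT]{FMT} J. Franke, Yu.I. Manin and Y. Tschinkel, Rational points of bounded height on Fano varieties, {\em Invent. Math.} {\bf 95} (1989), 421--435.

\bibitem[KMR]{KMR} Z. Klagsbrun, B. Mazur and K. Rubin, Disparity in Selmer ranks of quadratic twists of elliptic curves, {\em Ann. of Math.} {\bf 178} (2013), 287--320.

\bibitem[KM]{KM} D.Y. Kleinbock and G.A. Margulis, Bounded orbits of nonquasiunipotent flows on homogeneous spaces, {\em Amer. Math. Soc. Transl. Ser. 2} {\bf 171} (1996), 141--172.

\bibitem[KR]{KR} B. Kostant and S. Rallis, Orbits and representations associated with symmetric spaces, {\em Amer. J. Math.} {\bf 93} (1971), 753--809.

\bibitem[Ko]{Ko} R.E. Kottwitz, Tamagawa numbers, {\em Ann. of Math.} {\bf 127} (1988), 629--646.

\bibitem[Lan]{Lan} B. Landreau, A new proof of a theorem of van der Corput, {\em Bull. London Math. Soc.} {\bf 21} (1989), 366--368.

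\bibitem[La]{La} R.P. Langlands, {\em Euler products}, Yale University Press, 1971.

\bibitem[Li]{Li} S. Lichtenbaum, Duality theorems for curves over $p$-adic fields, {\em Invent. Math.} {\bf 7} (1969), 120--136.

\bibitem[MS]{MS} A. Mohammadi and A. Salehi Golsefidy, Translate of horospheres and counting problems, {\em Amer. J. Math.} {\bf 136} (2014), 1301--1346.

\bibitem[Pe]{Pe} E. Peyre, Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano, {\em Duke Math. J.} {\bf 79} (1995), 101--218.

\bibitem[PlR]{PlR} V. Platonov and A. Rapinchuk, {\em Algebraic groups and number theory}, Academic Press, 1994.

\bibitem[Po]{Po} B. Poonen, Average rank of elliptic curves, {\em S\'eminaire Bourbaki}, exp. 1049 (2011--2012).

\bibitem[PR]{PR} B. Poonen and E. Rains, Random maximal isotropic subspaces and Selmer groups, {\em J. Amer. Math. Soc.} {\bf 25} (2012), 245--269.

\bibitem[PSc]{PSc} B. Poonen and E.F. Schaefer, Explicit descent for Jacobians of cyclic covers of the projective line, {\em J. reine angew. Math.} {\bf 488} (1997), 141--188.

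\bibitem[PSt]{PSt} B. Poonen and M. Stoll, The Cassels--Tate pairing on polarized abelian varieties, {\em Ann. of Math.} {\bf 150} (1999), 1109--1149.

\bibitem[Sa]{Sa} J.-J. Sansuc, Groupe de Brauer et arithm\'etique des groupes alg\'ebriques lin\'eaires sur un corps de nombres, {\em J. reine angew. Math.} {\bf 327} (1981), 12--80.

\bibitem[SW]{SW} A. Shankar and X. Wang, Rational points on hyperelliptic curves having a marked non-Weierstrass point, {\em Compos. Math.} {\bf 154} (2018), 188--222.

\bibitem[Za]{Za} Yu.G. Zarhin, Noncommutative cohomology and Mumford groups, {\em Mat. Zametki} {\bf 15} (1974), 415--419.

\end{thebibliography}

\end{document}
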